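\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\TT{\mathbb{T}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\newtheorem{Def}{Definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{propos}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}{Remark}
\newtheorem*{citethm}{Theorem}

\title[Carleson's problem on non-trapping manifolds]{Pointwise convergence for the Schr\"odinger equation on non-trapping manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a Riemannian manifold of dimension $n\geq 2$ with the local smoothing effect, we prove that Schr\"odinger solutions with data in $H^s$, $s>\frac n{2(n+1)}$, converge almost everywhere to their data. This is the Euclidean exponent, and it cannot be lowered if the metric is flat on some open set. On an arbitrary manifold $s>1-\frac1{2(n+1)}$ suffices. The proof sums a semi-classical maximal estimate over short time intervals by means of the smoothing effect.
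\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a smooth Riemannian manifold of dimension $n\geq2$. We do not assume it complete, so $M$ may be a domain of $\RR^n$. Let $A$ be a non-negative self-adjoint operator on $L^2(M)$ which coincides on $C_0^\infty(M)$ with $-\Delta_g$, up to lower order terms with smooth coefficients. The main examples are the Laplacian of a complete manifold and the Dirichlet or Neumann Laplacian of a domain. Let $H^s_A$ be the domain of $(1+A)^{s/2}$ and consider
\begin{equation}\label{Schr}
i\partial_tu=Au\quad\text{on }\RR\times M,\qquad u_{|t=0}=u_0\in H^s_A.
\end{equation}
Carleson's problem asks for which $s$ we have $u(t,x)\to u_0(x)$ almost everywhere as $t\to0$.

In the Euclidean space the threshold is known. It is $\frac14$ on the line, by L.~Carleson \cite{Ca} and B.~Dahlberg--C.~Kenig \cite{DK}. In higher dimensions P.~Sj\"olin \cite{Sj} and L.~Vega \cite{Ve} obtained convergence for $s>\frac12$. J.~Bourgain \cite{Bo} showed that $s\geq\frac n{2(n+1)}$ is necessary. That $s>\frac n{2(n+1)}$ suffices is due to X.~Du--L.~Guth--X.~Li \cite{DGL} for $n=2$ and to X.~Du--R.~Zhang \cite{DZ} in general.

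Much less is known on manifolds. The condition $s>1$ always suffices (M.~Cowling \cite{Co}). X.~Wang--C.~Zhang \cite{WZ} proved convergence for $s>\frac12$ on the hyperbolic space. For general data, this is the best condition we know of there, and also for non-trapping perturbations of the Euclidean metric. On general compact manifolds they went below $1$ in dimensions $n\leq3$ only, with $s>\frac34$ for $n=2$ and $s>\frac9{10}$ for $n=3$.

Our method comes from the work of R.~Anton \cite{An} on Strichartz estimates in exterior domains (see also \cite{ST,BSS}). One proves an estimate on time intervals whose length depends on the frequency, with $L^2$ norms in space and time on the right-hand side. The smoothing effect then pays for the number of intervals. A maximal function suits this scheme, because its square is at most the sum of the squares of the maximal functions of the intervals. In the Euclidean space a reduction to short times is due to S.~Lee \cite{Lee}. Most of our work goes into the short time estimate, which is the theorem of Du and Zhang for variable coefficients.

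We use the following two notions.

\begin{Def}
Let $\sigma\geq0$. We say that $A$ has the smoothing effect with loss $\sigma$ if, for every $\chi\in C_0^\infty(M)$,
\begin{equation}\label{smooth}
\|\chi e^{-itA}u_0\|_{L^2([0,1],H^{1/2})}\leq C_\chi\|u_0\|_{H^\sigma_A}.
\end{equation}
Let $0<\alpha\leq n$. A compactly supported positive measure $\mu$ is $\alpha$-dimensional if $\mu(B(x,r))\leq Cr^\alpha$ for all balls. We put
$$s_\alpha=\frac n2-\frac{n\alpha}{2(n+1)},\qquad\text{so that}\quad s_n=\frac n{2(n+1)}.$$
\end{Def}

Our main estimate is local and makes no assumption on the geodesic flow.

\begin{propos}\label{LocEst}
Let $g$ be a smooth metric on $\RR^n$, Euclidean outside a compact set. Let $\mu$ be $\alpha$-dimensional, $s>s_\alpha$, and let $X\subset\RR^n$ be compact. For all $v\in C_0^\infty(\RR\times\RR^n)$ supported in $\RR\times X$,
\begin{equation}\label{locmax}
\big\|\sup_t|v|\big\|_{L^2(\mu)}\leq C\big(\|v\|_{L^2H^{s+\frac12}}+\|(i\partial_t+\Delta_g)v\|_{L^2H^{s-\frac12}}\big).
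\end{equation}
\end{propos}

The smoothing effect controls the right-hand side, and we deduce the following theorem. Pointwise values of $u$ are defined by its dyadic spectral series, whose terms are smooth.

\begin{thm}\label{Conv}
Assume that $A$ has the smoothing effect with loss $\sigma$. Let $\mu$ be $\alpha$-dimensional and $s>s_\alpha+\sigma$. Then the solution of \eqref{Schr} satisfies
$$\big\|\sup_{0\leq t\leq1}|u|\big\|_{L^2(\mu)}\leq C\|u_0\|_{H^s_A},$$
and $t\mapsto u(t,x)$ is continuous on $[0,1]$ for $\mu$-almost every $x$. In particular, if $s>\frac n{2(n+1)}+\sigma$, then $u(t,x)\to u_0(x)$ almost everywhere as $t\to0^+$.
\end{thm}

The next result shows that the exponent is optimal, and that the smoothing hypothesis cannot be dropped.

\begin{thm}\label{Div}
Assume one of the following:
\begin{enumerate}
\item[(i)] $A$ is the Euclidean Laplacian $-\Delta$ on some ball of $M$, and $s<\frac n{2(n+1)}$;
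\item[(ii)] $M=\RR^n/\ZZ^n$, $A=-\Delta$, and $s<\frac n{n+2}$.
\end{enumerate}
Then there are $u_0\in H^s_A$ and $t_j\to0^+$ such that $\sup_j|u(t_j,x)|=\infty$ on a set of positive measure.
\end{thm}

\begin{cor}\label{Examples}
Almost everywhere convergence holds for all $u_0\in H^s_A$ in the following cases.
\begin{enumerate}
\item[(a)] $s>\frac n{2(n+1)}$, and $M$ is either $\RR^n$ with a non-trapping metric which is Euclidean outside a compact set, or the exterior of a smooth compact non-trapping obstacle with Dirichlet or Neumann conditions. In these cases it fails for $s<\frac n{2(n+1)}$.
\item[(b)] $s>\frac n{2(n+1)}$, and $M$ is the hyperbolic space or any Riemannian symmetric space of non-compact type.
\item[(c)] $s>1-\frac1{2(n+1)}$, and $M$ and $A$ are arbitrary.
\end{enumerate}
\end{cor}

Thus (a) solves Carleson's problem for these geometries, apart from the endpoint. Part (b) lowers the exponent $\frac12$ of \cite{WZ}. Part (c) improves \cite{WZ} for every $n\geq3$, and goes below $1$ in all dimensions.

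\begin{rem}
We do not know whether (b) is optimal, since Bourgain's example is arithmetic and may not survive curvature. For compact manifolds, the best exponent valid on all of them lies between $\frac n{n+2}$ and $1-\frac1{2(n+1)}$, and we do not determine it.

On the torus $s>\frac n{n+2}$ is sufficient \cite{WZ,CLS}, so Theorem \ref{Div}(ii) gives the threshold there. The necessary condition in \cite{CLS} is $s\geq\frac n{2(n+1)}$. Our example is elementary and independent of the rest of the paper, and it may have been noticed elsewhere.
\end{rem}

Section \ref{MaxSect} contains the proof of Proposition \ref{LocEst}. We derive Theorem \ref{Conv} and Corollary \ref{Examples} in Section \ref{ConvSect}, and we prove Theorem \ref{Div} in Section \ref{DivSect}.

\section{Maximal estimate for variable coefficients}\label{MaxSect}

We first work at frequency $h^{-1}$, on a time interval of length comparable to $h$. The induction on scales follows \cite{DZ}, and rests on the alternative of Bourgain--Guth \cite{BG}. Curved tubes are straightened as in \cite{GHI}. Lemma \ref{Refined} is a form of the refined Strichartz estimate of \cite{DGL}; see \cite{CIW} for the weighted formulation and \cite{ILX} for refined decoupling with variable coefficients. We prove all these steps, and quote only decoupling and the multilinear Kakeya inequality for straight tubes.

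Subsection \ref{Pre} sets up the scales and Subsection \ref{Step} passes from one scale to the next. Subsection \ref{Trans} treats the transversal terms produced by this step. The short time estimate is proved in Subsection \ref{Short}, and the intervals are summed in Subsection \ref{Sum}.

\subsection{Preliminaries}\label{Pre}

Let $g$ be as in Proposition \ref{LocEst}, $p(x,\xi)=\sum g^{jk}(x)\xi_j\xi_k$ and $R=h^{-1}$. Fix $\chi,\beta\in C_0^\infty(\RR^n)$. By the WKB construction (\cite{BGT1}, \cite[Chapter 10]{Zw}), there is $t_0>0$ such that for $|t|\leq t_0$
\begin{equation}\label{WKB}
\chi\beta(hD)e^{iht\Delta_g}v_0(x)=R^{\frac n2}\int e^{iR\varphi(x,t,\xi)}a(x,t,\xi)f(\xi)\,d\xi+O(h^\infty)\|v_0\|_{L^2},
\end{equation}
uniformly in $(x,t)$. Here $f$ is the unitary semi-classical Fourier transform of $v_0$. The amplitude is bounded in $C^\infty$ and supported in a fixed compact set, on which $|t|\leq2t_0$. For $|t|\leq3t_0$ and $\xi$ in a large ball, the phase solves
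\begin{equation}\label{HJ}
\partial_t\varphi+p(x,\partial_x\varphi)=0,\qquad\varphi(x,0,\xi)=x\cdot\xi.
\end{equation}
The derivatives of $\varphi-x\cdot\xi$ are bounded, and $\partial_x\partial_\xi\varphi$ is close to the identity. By a finite decomposition we may suppose that $f$ is supported in a unit cube $\tau_0$.

We recall the two results that we quote.

\begin{citethm}[Decoupling, \cite{BD}]
Let $d\geq1$ and $q=\frac{2(d+2)}d$. Consider a boundedly overlapping family of balls of radius $O(K^{-1})$ in a bounded subset of $\RR^d$. For each ball $\tau$, let $F_\tau$ have its spectrum in the $K^{-2}$-neighbourhood of the part of the paraboloid above $\tau$. Then, for every $\eps>0$,
$$\Big\|\sum F_\tau\Big\|_{L^q(\RR^{d+1})}\leq C_\eps K^\eps\Big(\sum\|F_\tau\|_{L^q}^2\Big)^{\frac12}.$$
\end{citethm}

Neighbourhoods of thickness $K^{\eps-2}$ cost a further factor $K^{C\eps}$, as one sees by cutting them into layers.

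\begin{citethm}[Multilinear Kakeya, \cite{BCT,Gu,CV}]
Let $\TT_1,\dots,\TT_{n+1}$ be families of straight tubes of radius $r$ in $\RR^{n+1}$, with weights $b_T\geq0$. Assume that the unit directions of any $T_j\in\TT_j$ have determinant at least $\vartheta$ in absolute value. Then
$$\int\prod_j\Big(\sum_{T\in\TT_j}b_T1_T\Big)^{\frac1n}\leq C\vartheta^{-\frac1n}r^{n+1}\prod_j\Big(\sum_{T\in\TT_j}b_T\Big)^{\frac1n}.$$
\end{citethm}

Fix a small $\eps>0$. We may take $R$ large in terms of $\eps$. Let $K$ be a power of $2$ comparable to $R^\eps$. We write $X\lessapprox Y$ if $X\leq C_\eps R^{c(\eps)}Y$, where $c(\eps)\to0$ as $\eps\to0$. Constants $C$ in exponents do not depend on $\eps$.

Divide $\tau_0$ into $K^n$ equal cubes, its \emph{children}, and repeat. For a cube $\tau$ of side $\rho$ put $R_\tau=\rho^2R$. We stop when $R_\tau<K^{2n+2}$, and call such a cube a \emph{leaf}. A leaf satisfies $R_\tau\geq K^{2n}$. The number $J$ of generations satisfies $K^{2J}\leq R$.

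To a cube $\tau$ with centre $\xi_\tau$ we attach the coordinates
$$z=(z',z'')=\kappa_\tau(x,t)=\big(\rho R\,\partial_\xi\varphi(x,t,\xi_\tau),\ \rho^2Rt\big)\in\RR^n\times\RR$$
and the function
$$u_\tau(z)=\int_{[-\frac12,\frac12]^n}e^{i\Phi_\tau(z,\eta)}a(x,t,\xi_\tau+\rho\eta)f_\tau(\eta)\,d\eta,$$
where
$$\Phi_\tau=R\big(\varphi(x,t,\xi_\tau+\rho\eta)-\varphi(x,t,\xi_\tau)\big),\qquad f_\tau(\eta)=\rho^{\frac n2}f(\xi_\tau+\rho\eta).$$
Note that $\|f_\tau\|_{L^2}=\|f\|_{L^2(\tau)}$. We list three properties, all uniform in $\tau$.

First, Taylor's formula gives
\begin{equation}\label{phase}
\Phi_\tau=z'\cdot\eta+R_\tau\psi_\tau(z/R_\tau,\eta).
\end{equation}
Both $\psi_\tau$ and the amplitude are bounded in $C^\infty$ as functions of $(z/R_\tau,\eta)$, and $\partial_{z'}\partial_\eta\Phi_\tau$ is close to the identity. Hence $z\mapsto(\partial_\eta\Phi_\tau(z,\eta),z'')$ is bi-Lipschitz. The curves $\partial_\eta\Phi_\tau(\cdot,\eta)=\text{const}$ will be called \emph{rays}. They are graphs over $z''$, with bounded slope and with curvature $O(R_\tau^{-1})$.

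Second, there is a uniformly positive definite quadratic form $p_z$ such that
\begin{equation}\label{parab}
\partial_{z''}\Phi_\tau=-p_z(\partial_{z'}\Phi_\tau).
\end{equation}
Indeed, let $\omega$ and $\omega_\tau$ be the values of $\partial_x\varphi$ at $\xi_\tau+\rho\eta$ and at $\xi_\tau$. Differentiating \eqref{HJ} in $\xi$, we see that the curves $z'=\text{const}$ have velocity $\partial_\xi p(x,\omega_\tau)$. Since $p$ is quadratic in $\xi$, it follows that $\partial_{z''}\Phi_\tau=-\rho^{-2}p(x,\omega-\omega_\tau)$. Moreover $\partial_{z'}\Phi_\tau$ is the image of $\rho^{-1}(\omega-\omega_\tau)$ by a matrix close to the identity, which does not depend on $\eta$. This proves \eqref{parab}. Differentiating \eqref{parab} in $\eta$ shows that the rays have velocity
$$V(z,\eta)=\nabla p_z(\partial_{z'}\Phi_\tau(z,\eta)).$$

Third, let $\theta\subset\tau$ be a descendant of side $\rho/L$ and centre $\xi_\tau+\rho\eta_\theta$. Let $u_{\tau,\theta}$ be the part of the integral $u_\tau$ which comes from $\theta$, and put $\kappa_{\theta\tau}=\kappa_\theta\circ\kappa_\tau^{-1}$. Then
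\begin{equation}\label{rescale}
\kappa_{\theta\tau}(z)=\big(L^{-1}\partial_\eta\Phi_\tau(z,\eta_\theta),\,L^{-2}z''\big),\qquad|u_{\tau,\theta}|=L^{-\frac n2}|u_\theta\circ\kappa_{\theta\tau}|.
\end{equation}
In particular $\kappa_{\theta\tau}$ is Lipschitz with constant $C/L$.

Finally, for a finite positive measure $\nu$ on $\RR^{n+1}$ and $k\in\{n+1,n+2\}$ we define
$$E_k(u,\nu)=\sum_S\nu(S)^{\frac2k}\sup_S|u|^2,$$
where $S$ runs over the unit cubes of the integer lattice. We always restrict $\nu$ to the cubes which meet the support of the amplitude.

\subsection{From one scale to the next}\label{Step}

Let $\tau$ be a cube which is not a leaf. We denote by $B$ the dyadic cubes of side $K^2$ in the variable $z$, and by $z_B$ their centres. Children $\tau_1,\dots,\tau_{n+1}$ of $\tau$ are called \emph{transversal at $B$} if the vectors $(V(z_B,\eta_j),1)$ have determinant at least $K^{-n}$ in absolute value, whenever $\xi_\tau+\rho\eta_j\in\tau_j$ for all $j$. We put
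$$\mathcal T(\tau,\nu)=\sum_{\tau_1,\dots,\tau_{n+1}}\ \sum_B\nu(B)^{\frac2{n+1}}\prod_j\sup_{2B}|u_{\tau,\tau_j}|^{\frac2{n+1}},$$
where the inner sum is over those $B$ at which the children are transversal.

\begin{lem}\label{OneStep}
Given $\nu$ and $k$, there are measures $\nu_{\tau'}$, indexed by the children $\tau'$ of $\tau$, such that
\begin{equation}\label{transport}
\nu_{\tau'}(Z)\leq\nu\big(\kappa_{\tau'\tau}^{-1}(Z+B(0,CK))\big)
\end{equation}
for all Borel sets $Z$, and such that
\begin{align}
E_{n+2}(u_\tau,\nu)&\leq C_\eps K^{C\eps}\sum_{\tau'}E_{n+2}(u_{\tau'},\nu_{\tau'})\quad\text{if }k=n+2,\label{full}\\
E_{n+1}(u_\tau,\nu)&\leq C_\eps K^{C\eps-\frac2{n+1}}\sum_{\tau'}E_{n+1}(u_{\tau'},\nu_{\tau'})+K^C\mathcal T(\tau,\nu)\quad\text{if }k=n+1.\label{narrow}
\end{align}
Both inequalities hold up to an error $O(R^{-\infty})\sup_B\nu(B)^{2/k}\|f_\tau\|_{L^2}^2$.
\end{lem}

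\begin{proof}
Put $q=\frac{2k}{k-2}$. At most $R^C$ cubes $B$ meet the support of $u_\tau$. Fix one of them. Let $\phi_B$ be a cut-off at scale $K^2$, equal to $1$ on $B$ and supported in $2B$, and let $F_{\tau'}=\phi_Bu_{\tau,\tau'}$.

Since $K^4\leq R_\tau$, by \eqref{phase} the phase differs on $2B$ from its linear part at $z_B$ by a bounded function, smooth at scale $K^2$. Hence, up to a rapidly decreasing error of size $O(R^{-\infty})\|f_\tau\|_{L^2}$, the spectrum of $F_{\tau'}$ lies within $K^{\eps-2}$ of the image of $\tau'$ by $\partial_z\Phi_\tau(z_B,\cdot)$. By \eqref{parab} these images are caps of size $K^{-1}$ on an elliptic paraboloid. We omit such errors in the rest of the proof. As the spectrum is bounded, the inequalities of H\"older and Bernstein give
\begin{equation}\label{holder}
\sum_{S\subset B}\nu(S)^{\frac2k}\sup_S|u_\tau|^2\leq C\nu(B)^{\frac2k}\Big\|\sum_{\tau'}F_{\tau'}\Big\|_{L^q}^2.
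\end{equation}
If $k=n+2$, decoupling with $d=n$ yields
\begin{equation}\label{dec}
\Big\|\sum_{\tau'}F_{\tau'}\Big\|_{L^q}^2\leq C_\eps K^{C\eps}\sum_{\tau'}\|F_{\tau'}\|_{L^q}^2.
\end{equation}

Let now $k=n+1$. Call a child significant if $\|F_{\tau'}\|_{L^q}$ is at least $K^{-n}$ times the largest of these norms. The other children contribute at most this largest norm. Let $C_1$ be a large constant. There are two cases.

Suppose that the points $V(z_B,\eta_{\tau'})$, for $\tau'$ significant, lie within $C_1/K$ of an affine hyperplane. After an affine change of the frequency variables, the paraboloid is the standard one and the significant caps lie in $|\omega_n|\leq C/K$. Forgetting $\omega_n$, they lie within $CK^{\eps-2}$ of the paraboloid of dimension $n-1$, with bounded overlap. We apply decoupling with $d=n-1$ for each fixed value of the variable dual to $\omega_n$, and then Minkowski's inequality. This gives \eqref{dec} again.

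Otherwise, starting from any of these points, choose successively the point farthest from the affine span of the previous ones. The distances satisfy $d_1\geq\dots\geq d_n\geq C_1/K$, and the determinant is $d_1\cdots d_n$. In the associated orthonormal basis, the $i$-th coordinate of each edge issued from the first point is at most $d_i$. So moving the points by $O(K^{-1})$ changes the determinant by a factor at most $2$, if $C_1$ is large. We obtain $n+1$ significant children which are transversal at $B$. Then
$$\Big\|\sum_{\tau'}F_{\tau'}\Big\|_{L^q}\leq K^{2n}\prod_j\|F_{\tau_j}\|_{L^q}^{\frac1{n+1}}\leq K^C\prod_j\sup_{2B}|u_{\tau,\tau_j}|^{\frac1{n+1}},$$
and such cubes $B$ contribute at most $K^C\mathcal T(\tau,\nu)$.

It remains to sum over the cubes for which \eqref{dec} holds. Fix $\tau'$. For a unit cube $S'$ in the coordinates of $\tau'$, put $U_{S'}=\sup_{S'}|u_{\tau'}|$. Write $S'\sim B$ if $\kappa_{\tau'\tau}^{-1}(S')$ meets $2B$. This preimage has volume $O(K^{n+2})$ and diameter $O(K^2)$, so each $S'$ is related to $O(1)$ cubes $B$. By \eqref{rescale},
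$$\|F_{\tau'}\|_{L^q}^2\leq CK^{\frac{2(n+2)}q-n}\Big(\sum_{S'\sim B}U_{S'}^q\Big)^{\frac2q}=CK^{2-\frac{2(n+2)}k}\sum_{S'\sim B}c_{B,S'}^{\frac2k}U_{S'}^2,$$
where $c_{B,S'}=U_{S'}^q/\sum_{S''\sim B}U_{S''}^q$ (we discard $B$ if the sum vanishes). Define $\nu_{\tau'}$ by placing the mass $\sum_B\nu(B)c_{B,S'}$ at the centre of $S'$. Multiplying by $\nu(B)^{2/k}$ and summing over $B$, we get \eqref{full} and \eqref{narrow}.

Since $\sum_{S'}c_{B,S'}=1$, the mass of each $B$ is only redistributed among points at distance $O(K)$ from $\kappa_{\tau'\tau}(B)$, a set of diameter $O(K)$. This proves \eqref{transport}.
\end{proof}

We now iterate \eqref{full} down to the leaves. For a leaf $\theta$ and $l\in\ZZ^n$ with $|l|\leq CR$, put
$$b_{\theta,l}=\int\langle l-y\rangle^{-n-1}|\check f_\theta(y)|^2\,dy+R^{-n}\|f_\theta\|_{L^2}^2.$$
Then $\sum_lb_{\theta,l}\leq C\|f_\theta\|_{L^2}^2$. Since $R_\theta\leq K^{2n+2}$, formula \eqref{phase} shows that $u_\theta(\cdot,z'')$ is the image of $\check f_\theta$ by a kernel bounded by $K^C\langle z'-y\rangle^{-n-1}$. Therefore
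\begin{equation}\label{leaf}
|u_\theta(z)|^2\leq K^Cb_{\theta,l}\qquad\text{for }|z'-l|\leq C.
\end{equation}
Given $\tau\supset\theta$ and $L$ as in \eqref{rescale}, let $T$ be the $CR_\tau^{1/2}$-neighbourhood of the ray $\partial_\eta\Phi_\tau(z,\eta_\theta)=Ll$, and put $b_T=b_{\theta,l}$. We call these sets the \emph{tubes} of $\tau$.

\begin{lem}\label{Refined}
For every $\tau$ and every $\nu$,
$$E_{n+2}(u_\tau,\nu)\lessapprox\sum_Tb_T\,\nu(T)^{\frac2{n+2}}.$$
\end{lem}

\begin{proof}
Iterating \eqref{full} costs at most $(C_\eps K^{C\eps})^J\lessapprox1$. It produces measures $\nu_\theta$ for the leaves $\theta\subset\tau$. Each map from a parent to a child contracts distances, so \eqref{transport} still holds between $\tau$ and $\theta$, with $C$ doubled.

Above a given $l$ there are at most $K^C$ relevant unit cubes. By \eqref{transport} and \eqref{rescale}, their total $\nu_\theta$-mass is at most
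$$\nu\big(\{|\partial_\eta\Phi_\tau(z,\eta_\theta)-Ll|\leq CKL\}\big).$$
This is at most $\nu(T)$, because $L=(R_\tau/R_\theta)^{1/2}\leq R_\tau^{1/2}/K$. The lemma now follows from \eqref{leaf}. The errors from Lemma \ref{OneStep} are absorbed by the term $R^{-n}\|f_\theta\|^2_{L^2}$ in $b_{\theta,l}$, since the tubes of each leaf cover the support of $\nu$.
\end{proof}

\subsection{Estimate of the transversal terms}\label{Trans}

We measure the size of $\nu$ by
$$\gamma(\nu)=\sup_{z,\ r\geq K}r^{-\alpha}\nu(B(z,r)).$$

\begin{lem}\label{Broad}
If $\tau$ is not a leaf, then
$$\mathcal T(\tau,\nu)\lessapprox\gamma(\nu)^{\frac2{n+1}}R_\tau^{\frac\alpha{n+1}}\|f_\tau\|_{L^2}^2.$$
\end{lem}

\begin{proof}
There are at most $K^C$ choices of $\tau_1,\dots,\tau_{n+1}$, so we fix one. Tile the space by dyadic cubes $\Omega$ of side comparable to $cK^{-n}R_\tau$, with $c$ small. Let $\TT_j$ be the family of the tubes which come from leaves in $\tau_j$ and meet $3\Omega$. Let $m$ be the sum of the $b_T$ over these $n+1$ families. A tube meets at most $K^C$ cubes $3\Omega$. It therefore suffices to bound the contribution of the cubes $B\subset\Omega$, with $m$ in place of $\|f_\tau\|_{L^2}^2$.

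We may assume that the children are transversal at some $B\subset\Omega$. Since $\partial_zV=O(R_\tau^{-1})$, the directions of rays from the $n+1$ families, taken at any points of $10\Omega$, then have determinant $\gtrsim K^{-n}$.

Tile $\Omega$ by dyadic cubes $Q$ of side comparable to $R_\tau^{1/2}$. Let $m_j(Q)$ be the sum of the $b_T$ over the tubes $T\in\TT_j$ which meet $3Q$, and put $\bar m(Q)=\prod_jm_j(Q)^{1/(n+1)}$. We claim that
\begin{equation}\label{kakeya}
\sum_Q\bar m(Q)^{\frac{n+1}n}\lessapprox m^{\frac{n+1}n}.
\end{equation}
Denote by $T(r)$ the $r$-neighbourhood of the ray of $T$, and let
$$I(r)=r^{-n-1}\int_\Omega\prod_j\Big(\sum_{T\in\TT_j}b_T1_{T(r)}\Big)^{\frac1n}.$$
The left-hand side of \eqref{kakeya} is at most $CI(CR_\tau^{1/2})$. On a cube of side $(rR_\tau)^{1/2}$, each ray stays within $Cr$ of a straight line. Applying the multilinear Kakeya inequality on each such cube, we obtain
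$$I(r)\leq CK\,I\big(C(rR_\tau)^{\frac12}\big)\qquad\text{for }r\leq K^{-2n-1}R_\tau.$$
For larger $r$ we have trivially $I(r)\leq K^Cm^{(n+1)/n}$. This range is reached after $O(\log\frac1\eps)$ steps, which proves \eqref{kakeya}.

Next let $w_B\geq0$ be weights on the cubes $B\subset\Omega$. Apply Lemma \ref{Refined} to $f1_{\tau_j}$ and to the measure which has, for each $B$, the mass $w_B^{(n+2)/2}$ at a point of $2B$ where $|u_{\tau,\tau_j}|$ is maximal. With H\"older's inequality in $T$ this gives
$$\sum_Bw_B\sup_{2B}|u_{\tau,\tau_j}|^2\lessapprox m^{\frac n{n+2}}\Big(\sum_Q\sum_{B\subset Q}w_B^{\frac{n+2}2}m_j(Q)\Big)^{\frac2{n+2}}.$$
If $m_j(Q)=0$, then $u_{\tau,\tau_j}$ vanishes on $2B$ for all $B\subset Q$, and we discard $Q$. For the remaining cubes we choose
$$w_B=\nu(B)^{\frac2{n+1}}\big(\bar m(Q)/m_j(Q)\big)^{\frac2{n+2}},\qquad B\subset Q.$$
The geometric mean of these weights over $j$ is $\nu(B)^{2/(n+1)}$. By the inequality of arithmetic and geometric means, the contribution of $\Omega$ is
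\begin{equation}\label{contrib}
\lessapprox m^{\frac n{n+2}}\Big(\sum_Q\sum_{B\subset Q}\nu(B)^{\frac{n+2}{n+1}}\bar m(Q)\Big)^{\frac2{n+2}}.
\end{equation}
Write $\gamma=\gamma(\nu)$. We have $\nu(B)\leq K^C\gamma$, $\nu(Q)\leq C\gamma R_\tau^{\alpha/2}$ and $\nu(\Omega)\leq C\gamma R_\tau^\alpha$. By H\"older's inequality and \eqref{kakeya}, the double sum is
$$\lessapprox\gamma^{\frac1{n+1}}\Big(\sum_Q\nu(Q)^{n+1}\Big)^{\frac1{n+1}}m\lessapprox\gamma^{\frac{n+2}{n+1}}R_\tau^{\frac{\alpha(n+2)}{2(n+1)}}m.$$
Inserting this in \eqref{contrib} gives the result.
\end{proof}

\subsection{The semi-classical maximal estimate}\label{Short}

\begin{propos}\label{Semi}
Let $\mu$ be $\alpha$-dimensional and $s>s_\alpha$. For $0<h\leq1$,
\begin{equation}\label{semimax}
\Big\|\sup_{|t|\leq t_0h}\big|\chi\beta(hD)e^{it\Delta_g}v_0\big|\Big\|_{L^2(\mu)}\leq Ch^{-s}\|v_0\|_{L^2}.
\end{equation}
\end{propos}

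\begin{proof}
Let $\mathcal M_j$ be the best constant in
\begin{equation}\label{induct}
E_{n+1}(u_\tau,\nu)\leq\mathcal M_j\,\gamma(\nu)^{\frac2{n+1}}R_\tau^{\frac\alpha{n+1}}\|f_\tau\|_{L^2}^2,
\end{equation}
over all $f$, all $\nu$ and all cubes $\tau$ of generation $j$. By \eqref{leaf}, $\mathcal M_J\leq K^C$.

Let $\tau'$ be a child of $\tau$ and $r\geq K$. By \eqref{rescale}, the preimage under $\kappa_{\tau'\tau}$ of a ball of radius $r+CK$ lies in a curved tube of width $CKr$ and length $CK^2r$. Such a tube is covered by $O(K)$ balls of radius $Kr$. Thus \eqref{transport} implies
$$\gamma(\nu_{\tau'})\leq CK^{1+\alpha}\gamma(\nu).$$
We also have $R_{\tau'}=K^{-2}R_\tau$ and $\sum_{\tau'}\|f_{\tau'}\|_{L^2}^2=\|f_\tau\|_{L^2}^2$. When we insert \eqref{induct} for the children in \eqref{narrow}, the powers of $K$ cancel:
$$K^{-\frac2{n+1}}\,K^{\frac{2(1+\alpha)}{n+1}}\,K^{-\frac{2\alpha}{n+1}}=1.$$
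With Lemma \ref{Broad} we get $\mathcal M_j\leq C_\eps K^{C\eps}\mathcal M_{j+1}+C_\eps R^{c(\eps)}$. Hence $\mathcal M_0\lessapprox1$.

Let $t(x)\in[-t_0,t_0]$ be a Borel function, and let $\nu$ be the image of $R^\alpha\mu$ by $x\mapsto\kappa_{\tau_0}(x,t(x))$. The map $R^{-1}\kappa_{\tau_0}$ is bi-Lipschitz, so $\nu(B(z,r))\leq Cr^\alpha$ for all $r$. In particular $\gamma(\nu)\leq C$ and $\nu(S)\leq C\nu(S)^{2/(n+1)}$. The square of the $L^2(\mu)$ norm of the main term of \eqref{WKB}, evaluated at $t=t(x)$, is therefore at most
$$CR^{n-\alpha}E_{n+1}(u_{\tau_0},\nu)\lessapprox R^{n-\alpha+\frac\alpha{n+1}}\|f\|_{L^2}^2=R^{2s_\alpha}\|f\|_{L^2}^2.$$
Taking $\eps$ small proves \eqref{semimax} for small $h$. For the other values of $h$ it follows from Bernstein's inequality.
\end{proof}

\subsection{Proof of Proposition \ref{LocEst}}\label{Sum}

Let $v=\sum_hv_h$ be a Littlewood--Paley decomposition in $x$, over dyadic $h\leq1$. Choose $\beta$ with $\beta(hD)v_h=v_h$ and $\chi=1$ on $X$, so that $v=\sum_h\chi\beta(hD)v_h$. Put $G_h=(i\partial_t+\Delta_g)v_h$ and fix $s'\in(s_\alpha,s)$.

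Take a partition of unity $\sum_j\phi_j(t)=1$, subordinate to intervals $I_j$ of length $t_0h$ with bounded overlap, and with $|\phi_j'|\leq Ch^{-1}$. Duhamel's formula reads
$$\phi_jv_h(t)=-i\int_{-\infty}^te^{i(t-t')\Delta_g}(\phi_jG_h+i\phi_j'v_h)(t')\,dt'.$$
By Minkowski's inequality, \eqref{semimax} and the Cauchy--Schwarz inequality in $t'$,
$$\big\|\sup_t|\chi\phi_jv_h|\big\|_{L^2(\mu)}\leq Ch^{-s'}\big(h^{-\frac12}\|v_h\|_{L^2(I_j\times\RR^n)}+h^{\frac12}\|G_h\|_{L^2(I_j\times\RR^n)}\big).$$
We square and sum over $j$, using $\sup_t|v_h|^2\leq C\sum_j\sup_t|\phi_jv_h|^2$. This gives
\begin{equation}\label{summed}
\big\|\sup_t|\chi v_h|\big\|_{L^2(\mu)}\leq Ch^{-s'}\big(h^{-\frac12}\|v_h\|_{L^2L^2}+h^{\frac12}\|G_h\|_{L^2L^2}\big).
\end{equation}
The commutator of $\Delta_g$ with the Littlewood--Paley projection maps $H^{s+1/2}$ to $L^2$ with norm $O(h^{s-1/2})$. So the parenthesis in \eqref{summed} is at most $Ch^s$ times the right-hand side of \eqref{locmax}. Since $s>s'$, we can sum over $h$. \qed

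\section{Almost everywhere convergence}\label{ConvSect}

\begin{proof}[Proof of Theorem \ref{Conv}]
For dyadic $\lambda\geq1$, let $u_{0,\lambda}$ be the spectral projection of $u_0$ on $\lambda\leq(1+A)^{1/2}<2\lambda$. The function $u_\lambda=e^{-itA}u_{0,\lambda}$ is smooth on $\RR\times M$. Let $I=[-1,2]$ and $\chi\in C_0^\infty(M)$. We apply \eqref{smooth} to $A^ku_{0,\lambda}$, on three unit intervals, and get
$$\|\chi A^ku_\lambda\|_{L^2(I,H^{1/2})}\leq C\lambda^{2k+\sigma}\|u_{0,\lambda}\|_{L^2},\qquad k=0,1,\dots$$
Interior elliptic regularity and interpolation then give, for every $s'\geq0$ and every $\chi$,
\begin{equation}\label{smoothk}
\|\chi u_\lambda\|_{L^2(I,H^{s'+1/2})}\leq C\lambda^{s'+\sigma}\|u_{0,\lambda}\|_{L^2}.
\end{equation}

Take $s_\alpha<s'<s-\sigma$. Let $\chi$ be supported in a coordinate chart, and extend the metric from a neighbourhood of its support to $\RR^n$. Let $\psi\in C_0^\infty(I)$ equal $1$ on $[0,1]$, and put $v=\psi(t)\chi(x)u_\lambda$. Then $(i\partial_t+\Delta_g)v$ is the image of $u_\lambda$ by a first order operator in $x$ with smooth compactly supported coefficients. Proposition \ref{LocEst} and \eqref{smoothk} yield
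$$\big\|\sup_{0\leq t\leq1}|\chi u_\lambda|\big\|_{L^2(\mu)}\leq C\lambda^{s'+\sigma}\|u_{0,\lambda}\|_{L^2}\leq C\lambda^{s'+\sigma-s}\|u_0\|_{H^s_A}.$$
Summing over $\lambda$ and over finitely many charts, we obtain the maximal estimate. We also see that, for $\mu$-almost every $x$, the series $\sum_\lambda u_\lambda(t,x)$ converges uniformly on $[0,1]$. Its sum is therefore continuous in $t$.

For the last assertion, take $\alpha=n$ and let $\mu$ be the Riemannian measure restricted to a compact set.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Examples}]
Estimate \eqref{smooth} is known with $\sigma=0$ in the cases (a) and (b). See \cite{CKS,Doi} for non-trapping metrics, \cite[Proposition 2.7 and Remark 1.2]{BGT2} for non-trapping obstacles, and \cite{Doi,Ka} for the hyperbolic space and symmetric spaces. The failure of convergence in (a) is Theorem \ref{Div}(i).

In general, multiplication by $\chi$ maps $H^0_A$ to $L^2$ and $H^2_A$ to $H^2$, hence $H^{1/2}_A$ to $H^{1/2}$. So \eqref{smooth} always holds with $\sigma=\frac12$. This gives (c), because $s_n+\frac12=1-\frac1{2(n+1)}$.
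\end{proof}

\begin{rem}
If \eqref{smooth} holds for every $\sigma>0$, we still get convergence for $s>\frac n{2(n+1)}$. By \cite{Bu}, this covers the Dirichlet problem outside several strictly convex obstacles satisfying Ikawa's conditions. The exponent is then optimal, by Theorem \ref{Div}(i).
\end{rem}

\section{Divergence below the threshold}\label{DivSect}

We may assume $s\geq0$. Given a sequence $t_j\to0^+$, put $\mathcal Su_0=\sup_j|e^{-it_jA}u_0|$. Suppose that $\mathcal Su_0$ is finite almost everywhere on a ball, for every $u_0\in H^s_A$. By Banach's principle and Nikishin's theorem \cite[Chapter VI]{GR}, this ball contains a set $E$ of positive measure such that
\begin{equation}\label{weak}
\|\mathcal Su_0\|_{L^{2,\infty}(E)}\leq C\|u_0\|_{H^s_A}.
\end{equation}
In each case of Theorem \ref{Div} we choose a sequence for which \eqref{weak} is impossible.

\subsection{Manifolds with a flat ball}

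Suppose that $A=-\Delta$ on the Euclidean ball $B(0,5r)\subset M$, and let $s<s_n$. Bourgain \cite{Bo} constructs $\lambda_k\to\infty$ and functions $f_k$ with $\|f_k\|_{L^2(\RR^n)}=1$ and spectrum in $|\xi|\leq C\lambda_k$, such that
$$\lambda_k^{-s}\Big\|\sup_{0<t<C/\lambda_k}|e^{it\Delta}f_k|\Big\|_{L^1(B(0,1))}\to\infty.$$
(The times selected in his construction are $O(\lambda_k^{-1})$.) After a fixed dilation and a change of notation, the ball is $B(0,r)$, the spectrum lies in $|\xi|\leq\lambda_k$, and the times lie in $(0,r/(4\lambda_k))$. For each $k$ we keep only finitely many times, in such a way that the corresponding maximal function $F_k$ still satisfies
$$\lambda_k^{-s}\|F_k\|_{L^1(B(0,r))}\to\infty.$$
Let $(t_j)$ enumerate all these times, and assume \eqref{weak} with $E\subset B(0,r)$.

Take $\chi\in C_0^\infty(B(0,3r))$ equal to $1$ on $B(0,2r)$. For $|y|\leq2r$ put $u_0=\chi f_k(\cdot-y)$. Then $\|u_0\|_{H^s_A}\leq C\lambda_k^s$. During the times under consideration, frequencies $|\xi|\leq\lambda_k$ travel a distance at most $r/2$. By non-stationary phase, up to errors $O(\lambda_k^{-\infty})$ in $C^\infty$, the Euclidean solution $e^{it\Delta}u_0$ vanishes outside $B(0,4r)$ and equals $e^{it\Delta}f_k(\cdot-y)$ on $B(0,r)$.

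After a cut-off in $B(0,5r)$, it solves \eqref{Schr} with an error $O(\lambda_k^{-\infty})$ in every space $H^m_A$. By Duhamel's formula and interior regularity, it agrees with $e^{-itA}u_0$ up to $O(\lambda_k^{-\infty})$, uniformly on $B(0,r)$. Thus \eqref{weak} implies
$$\int_EF_k(x-y)\,dx\leq C\lambda_k^s.$$
Integrating over $|y|\leq2r$, we get $|E|\,\|F_k\|_{L^1(B(0,r))}\leq C\lambda_k^s$, a contradiction. This proves Theorem \ref{Div}(i).

\subsection{The torus}

We use a lattice on which $|k|^2$ is highly divisible, in the spirit of the isotropic subspaces of finite field restriction theory \cite{MT}. The Galilean shift which spreads out the points of concentration is as in \cite{LR}.

Let $P\equiv1\pmod4$ be a large prime. Write $P=\varpi\bar\varpi$, where $\varpi$ and $\bar\varpi$ are coprime Gaussian integers. With $m=\lfloor n/2\rfloor$ and $\ZZ^2=\ZZ[i]$, let
$$\Gamma=(\varpi^2\ZZ[i])^m\times(P\ZZ)^{n-2m}\subset\ZZ^n.$$
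This lattice is a rotation of $P\ZZ^n$. So it has index $P^n$, and $k\cdot k'\in P^2\ZZ$ for all $k,k'\in\Gamma$. It also contains $P^2\ZZ^n$. Put $N=P^{1+2/n}$. For $b\in\ZZ^n$ with $|b|\leq CP$, let
$$u_0(x)=\sum_{k\in\Gamma,\ |k|\leq N}e^{2\pi i(k+b)\cdot x}.$$
The number of terms is comparable to $P^2$, so $\|u_0\|_{H^s}\leq CN^sP$.

At the time $t=a/(2\pi P^2)$, with $a\in\ZZ$, the terms $a|k|^2/P^2$ are integers. Therefore
$$|u(t,x)|=\Big|\sum_{k\in\Gamma,\ |k|\leq N}e^{2\pi ik\cdot(x-2ab/P^2)}\Big|\geq cP^2$$
on the set
$$X_a=\Big\{x\in\RR^n/\ZZ^n:\ \dist\big(x-2abP^{-2},\,P^{-2}\Gamma\big)\leq\tfrac1{10N}\Big\}.$$
This set has measure comparable to $P^nN^{-n}=P^{-2}$. Moreover $X_a$ can meet $X_{a+d}$ only if
\begin{equation}\label{bad}
\dist(2db,\Gamma)\leq P^{1-\frac2n}.
\end{equation}

Choose the class of $b$ uniformly at random in $\ZZ^n/\Gamma$, and let $0<|d|<P^2$. If $P\nmid d$, then $2db$ is also uniformly distributed. The probability of \eqref{bad} is then at most $CP^{n-2}P^{-n}=CP^{-2}$. If $P\mid d$, the $m$ Gaussian components of $2db$ are independent and uniformly distributed in $\varpi\ZZ[i]/\varpi^2\ZZ[i]$. The probability of \eqref{bad} is then at most
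$$C\big(P^{-1}+P^{-\frac4n}\big)^m\leq CP^{-1},$$
since $m\geq1$ and $4m\geq n$. So the expected number of $d$ satisfying \eqref{bad} is bounded, and we fix $b$ for which this number is $O(1)$. The sets $X_a$, $1\leq a\leq P^2/\log P$, then have bounded overlap. Their union has measure at least $c/\log P$.

Let $(t_j)$ enumerate the times $a/(2\pi P^2)$, $1\leq a\leq P^2/\log P$, for all such primes. This sequence tends to $0$. If \eqref{weak} holds, averaging over translations shows that it holds with $E$ equal to the whole torus. Applied to $u_0$, it gives
$$P^2(\log P)^{-\frac12}\leq CP^{1+s(1+\frac2n)}.$$
Letting $P\to\infty$, we obtain $s\geq\frac n{n+2}$. This proves Theorem \ref{Div}(ii).

\end{document}
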